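\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IF}{\mathbb{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\od}{\mathrm{od}}

\begin{document}

\title[Riesz transforms and isoperimetry]{Riesz Transforms and Isoperimetry on Covering Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

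\begin{abstract}
We construct covering manifolds of closed manifolds, with amenable deck group, on which the Riesz transform is unbounded on $L^p$ for every $p>2$. The norm of $\nabla(\Delta+\kappa)^{-1/2}$ grows like $\kappa^{1/p-1/2}$ as $\kappa\to0$, which is the fastest rate possible under bounded curvature. We also show that isoperimetry does not determine the decay of the heat kernel on such manifolds. For every $\theta\in[1,2]$, there is a finitely generated amenable group whose spectral profile is comparable, at all scales, to the $\theta$-th power of a prescribed slowly decreasing isoperimetric profile. Hence Cheeger's inequality is not sharp on groups. Its sharpness fails already for a solvable group of derived length three.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Delta$ be the nonnegative Laplace operator. In $\IR^n$, the Riesz transform $\nabla\Delta^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$. This is one reason why estimates for the heat semigroup can be exchanged for Sobolev inequalities.

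Strichartz \cite{Str83} asked for which complete manifolds the same is true. For $1<p\le2$ there is no obstruction: the conjecture of Coulhon and Duong, which grew out of \cite{CD99}, was recently proved by Chen, Jiang, Li and Li \cite{CJLL26}. For $p>2$, the basic results concern the local Riesz transform.

\begin{theorem}[\cite{Bak87}]\label{thm:bakry}
If $M$ is complete and $Ric\ge-\Lambda_0$, then $\nabla(\Delta+\kappa)^{-1/2}$ is bounded on $L^p(M)$ for all $1<p<\infty$ and all sufficiently large $\kappa$.
\end{theorem}

Han and Wang extended this to the covariant derivative of forms, settling a conjecture from \cite{BDG23}.

\begin{theorem}[\cite{HW26}]\label{thm:HW}
If $M$ is complete and $\|Rm\|\le\Lambda_0$, then $\nabla(\Delta_j+\kappa)^{-1/2}$ is bounded on $L^p$ for all $1<p<\infty$, all degrees $j$ and all sufficiently large $\kappa$.
\end{theorem}

Thus curvature bounds control the small scales, and it remains to understand the limit $\kappa\to0$. The connected sum of two Euclidean spaces shows that some uniformity at infinity is needed, even for $j=0$ \cite{CD99}. A very strong form of uniformity is periodicity. Let $\Gamma$ be a finitely generated group. By a \emph{$\Gamma$-cover} we mean a connected normal Riemannian covering of a closed manifold with deck group $\Gamma$. Such covers exist in every dimension $n\ge2$, and their curvature is bounded together with all its derivatives.

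On a $\Gamma$-cover, the Riesz transform is bounded for all $1<p<\infty$ if $\Gamma$ is non-amenable \cite{Loh85,ACDH04} or has polynomial growth \cite{Dun04}. The remaining case is that of amenable groups of superpolynomial growth.

This case contains a more basic question. For $p=1,2$, define
\begin{equation*}
\Phi_p^M(v):=\inf\bigg\{\frac{\int_M|\nabla\varphi|^p}{\int_M|\varphi|^p}:\ 0\ne\varphi\in C_c^\infty(M),\ \mu(\supp\varphi)\le v\bigg\}.
\end{equation*}
Then $\Phi_1^M$ is the \emph{isoperimetric profile}. The function $\Phi_2^M$ is the \emph{spectral profile}, which governs the decay of the heat kernel \cite{Gri94}. Their discrete versions $\Phi_p^\Gamma$ are recalled in Section~\ref{sec2}. On groups and their covers, Cheeger's inequality and its elementary converse read
\begin{equation}\label{eq:cheeger}
c\,\Phi_1(v)^2\le\Phi_2(v)\le C\,\Phi_1(v),\qquad v\ge1.
\end{equation}
Coulhon and Ledoux \cite{CL94} constructed manifolds of bounded geometry on which the first inequality is far from sharp, and related this to the Riesz transform. Their manifolds are not periodic. For groups, it is a long-standing question whether
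\begin{equation}\label{eq:question}
\Phi_2\simeq\Phi_1^2
\end{equation}
always holds, up to constant factors in the value and in the argument. See \cite{Cou00,PS99} and the discussions in \cite{BPS12,SZ16,BZ21}. The relation holds for groups of polynomial growth, for polycyclic groups, for the classical wreath products \cite{Ers03,BPS12}, and for the groups with prescribed profiles of Brieussel and Zheng \cite{BZ21}.

We answer both questions in the negative. We write $A\asymp B$ if $A/B$ is bounded above and below by positive constants.

\begin{theorem}[\textbf{Main result}]\label{thm:main}
Let $1\le\theta\le2$. Let $\omega:[1,\infty)\to[1,\infty)$ be nondecreasing and unbounded, with $\omega(1)=1$ and $x^{-1/5}\omega(x)$ nonincreasing. Then there is a finitely generated elementary amenable group $\Gamma$ such that the following hold for every $\Gamma$-cover $M$.
\begin{itemize}
\item[(i)] For all $v\ge e$,
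\begin{equation*}
\Phi_1^\Gamma(v)\asymp\Phi_1^M(v)\asymp\frac1{\omega(\log v)},\qquad
\Phi_2^\Gamma(v)\asymp\Phi_2^M(v)\asymp\frac1{\omega(\log v)^\theta}.
\end{equation*}
\item[(ii)] If $\theta=1$, then for every $2<p<\infty$, $t\ge1$ and $0<\kappa\le1$,
\begin{equation}\label{eq:rates}
\|\nabla e^{-t\Delta}\|_{p,p}\asymp t^{-\frac1p},\qquad
\|\nabla(\Delta+\kappa)^{-1/2}\|_{p,p}\asymp\kappa^{\frac1p-\frac12},
\end{equation}
and $\nabla\Delta^{-1/2}$ is unbounded on $L^p(M)$.
\end{itemize}
\end{theorem}

\begin{remark}
By (i), every exponent allowed by \eqref{eq:cheeger} occurs. The upper bounds in \eqref{eq:rates} hold on every complete manifold with Ricci curvature bounded below (Lemma~\ref{lm:upper}). So in general periodicity does not improve at all the dependence on $\kappa$ in Theorem~\ref{thm:bakry}, which is the case $j=0$ of Theorem~\ref{thm:HW}. The exponent $1/5$ has not been optimized.
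\end{remark}

Let $H(x,y,t)$ be the heat kernel of $M$. Taking $\omega(x)=x^\sigma$, we obtain the following.

\begin{corollary}\label{cor:heat}
Let $0<\sigma\le\frac15$ and $1\le\theta\le2$. There is a $\Gamma$-cover $M$ such that, for large $v$ and $t$,
\begin{equation*}
\Phi_1^M(v)\asymp(\log v)^{-\sigma},\qquad -\log\sup_{x\in M}H(x,x,t)\asymp t^{\frac1{1+\sigma\theta}}.
\end{equation*}
In particular, on covering manifolds neither the isoperimetric profile nor the decay of the heat kernel determines the other.
\end{corollary}

The relation \eqref{eq:question} is not saved by solvability.

\begin{theorem}\label{thm:solv}
There are a finitely generated solvable group $\Gamma$ of derived length at most three, a constant $c>0$ and a sequence $v_k\to\infty$ such that
\begin{equation*}
\Phi_2^\Gamma(v_k^{10})\ge c\,\Phi_1^\Gamma(v_k)\quad\text{for all }k.
\end{equation*}
\end{theorem}

For the Riesz transform, one can also take the manifold to be simply connected.

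\begin{theorem}\label{thm:univ}
In every dimension $n\ge4$ there is a closed manifold such that, for every Riemannian metric on it, the conclusions of Theorem~\ref{thm:main}(ii) hold on its universal cover.
\end{theorem}

The idea behind Theorem~\ref{thm:main} is as follows. We attach generators of a large finite group $L$ to the $n$ sites of a three-dimensional discrete torus, and let a walker apply the generators at its current site. All the generators together have a spectral gap, but they generate a small subgroup as soon as one site is omitted. Forbidding one site therefore produces a small set with isoperimetric ratio about $1/n$. The corresponding eigenvalue is not $1/n^2$, because a point has positive capacity in dimension three. For a cubic torus it is $1/n$, and elongating the torus gives the intermediate exponents.

Several tools are taken from earlier work. The finite groups are assembled by a diagonal product, as in \cite{KP13,BZ21}. The spectral gap of $L$ comes from the angle method of \cite{FNW92,DJ02,EJ10} and the detectability lemma, in the form given in \cite{AAV16}. The role of capacity is familiar from the relaxation time of lamplighter chains \cite{PR04}.

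\section{Preliminary}\label{sec2}

We write $A\lesssim B$ if $A\le CB$, where $C$ does not depend on the functions, scales and indices involved.

\subsection{Profiles of groups}
Let $S$ be a finite symmetric family of generators of a group $\Gamma$. For $1\le p<\infty$, put
\begin{equation*}
\cE_p(f):=\sum_{g\in\Gamma}\sum_{s\in S}|f(gs)-f(g)|^p,\qquad
\Phi_p^\Gamma(v):=\inf\bigg\{\frac{\cE_p(f)}{\|f\|_p^p}:\ 0<|\supp f|\le v\bigg\}.
\end{equation*}
Changing $S$ changes these quantities by bounded factors. By the co-area formula, indicator functions suffice when $p=1$.

Let $G$ be a quotient of $\Gamma$, equipped with the image of the family $S$. Replacing $f$ by its $\ell^p$ norms on the fibers preserves $\|f\|_p$, and increases neither $\cE_p$ nor the size of the support. Hence
\begin{equation}\label{eq:quot}
\Phi_p^\Gamma(v)\ge\Phi_p^G(v).
\end{equation}

\subsection{Discretization}
We recall the standard comparison between $\Gamma$ and a $\Gamma$-cover $M$ (cf. \cite{CS95}). Choose $0\le\chi\in C_c^\infty(M)$ whose translates $\chi_g(x)=\chi(g^{-1}x)$ sum to $1$. Define
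\begin{equation*}
\sE u:=\sum_gu(g)\chi_g,\qquad \sR\varphi(g):=\frac{\int\varphi\chi_g}{\int\chi}.
\end{equation*}
Both operators are bounded in all $L^p$ norms, and $\langle\varphi,\sE u\rangle=(\int\chi)\langle\sR\varphi,u\rangle$. Let $U$ be a bounded connected smooth domain containing the supports of $\chi$ and of all $\chi_s$, $s\in S$. On $gU$, the functions $\sE u-u(g)$ and $\nabla\sE u$ are bounded by the differences of $u$ near $g$. Together with the Poincar\'e inequality on $gU$, this gives
\begin{align}
\|\nabla\sE u\|_p^p&\lesssim\cE_p(u),&\|u\|_p^p&\lesssim\|\sE u\|_p^p+\cE_p(u),\label{eq:ext}\\
\cE_p(\sR\varphi)&\lesssim\|\nabla\varphi\|_p^p,&\|\varphi\|_p^p&\lesssim\|\sR\varphi\|_p^p+\|\nabla\varphi\|_p^p.\label{eq:res}
\end{align}

\begin{lemma}\label{lm:disc}
Let $\Gamma$ be infinite and amenable. There is $C$ such that, for $p=1,2$ and all large $v$,
\begin{equation*}
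\Phi_p^M(Cv)\le C\,\Phi_p^\Gamma(v),\qquad\Phi_p^\Gamma(Cv)\le C\,\Phi_p^M(v).
\end{equation*}
\end{lemma}

\begin{proof}
The first inequality follows from \eqref{eq:ext}, since $\Phi_p^\Gamma(v)\to0$.

For the second, let $\mu(\supp\varphi)\le v$. Let $F$ be the set of $g$ such that $\supp\varphi$ fills at least half of $gU$. Then $|F|\le Cv$. For $g\notin F$, the Poincar\'e inequality gives $|\sR\varphi(g)|^p\lesssim\int_{gU}|\nabla\varphi|^p$. By \eqref{eq:res}, the function $u=1_F\sR\varphi$ satisfies
\begin{equation*}
\cE_p(u)\lesssim\|\nabla\varphi\|_p^p,\qquad\|\varphi\|_p^p\lesssim\|u\|_p^p+\|\nabla\varphi\|_p^p.
\end{equation*}
Thus $\|\varphi\|_p^p\lesssim\big(1+\Phi_p^\Gamma(Cv)^{-1}\big)\|\nabla\varphi\|_p^p$, and $\Phi_p^\Gamma$ is bounded above.
\end{proof}

\subsection{Gradient estimates}
Put $\bG_p(t):=\|\nabla e^{-t\Delta}\|_{p,p}$. This is a nonincreasing function of $t$.

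\begin{lemma}\label{lm:upper}
Let $M$ be complete with Ricci curvature bounded below, and let $2<p<\infty$. Then $\bG_p(t)\lesssim t^{-1/2}$ for $t\le1$ and $\bG_p(t)\lesssim t^{-1/p}$ for $t\ge1$. Moreover,
\begin{equation*}
\|\nabla(\Delta+\kappa)^{-1/2}\|_{p,p}\lesssim\kappa^{\frac1p-\frac12},\qquad0<\kappa\le1.
\end{equation*}
\end{lemma}

\begin{proof}
The spectral theorem gives $\bG_2(t)\le t^{-1/2}$. The reverse Poincar\'e inequality \cite[Section 4.7]{BGL14} gives $\bG_\infty(t)\lesssim\min(t,1)^{-1/2}$. The bounds for $\bG_p$ follow by interpolation. Fix $\kappa_0\ge1$ for which Theorem~\ref{thm:bakry} applies. Then
\begin{equation*}
\nabla(\Delta+\kappa)^{-1/2}-\nabla(\Delta+\kappa_0)^{-1/2}=\frac1{\sqrt\pi}\int_0^\infty t^{-\frac12}(e^{-\kappa t}-e^{-\kappa_0t})\nabla e^{-t\Delta}\,dt.
\end{equation*}
The norm of the right side is at most $C+C\int_1^\infty t^{-\frac12-\frac1p}e^{-\kappa t}dt\lesssim\kappa^{\frac1p-\frac12}$.
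\end{proof}

\subsection{A Hardy inequality on boxes}

\begin{lemma}\label{lm:hardy}
Let $a\ge b$ be powers of $2$, and let $B=[0,a)\times[0,b)^2\subset\IZ^3$. For $\varphi:B\to\mathbb C$, let $\cE_B(\varphi)$ be the sum of $|\varphi(x)-\varphi(x')|^2$ over the edges of $B$. Then, for every $y\in B$,
\begin{equation*}
\sum_{x\in B}|\varphi(x)|^2\lesssim|B|\,|\varphi(y)|^2+(|B|+a^2)\,\cE_B(\varphi),
\end{equation*}
with an absolute constant.
\end{lemma}

\begin{proof}
Fix $x\in B$. For $r=1,2,4,\dots,a$, let $B_r$ be the dyadic box containing $x$ with sides $r$, $\min(r,b)$, $\min(r,b)$. By the Poincar\'e inequality on $B_{2r}$, the averages of $\varphi$ over $B_r$ and $B_{2r}$ differ by at most
\begin{equation*}
Cr|B_r|^{-1/2}\cE_B(\varphi)^{1/2}=C\frac{\sqrt r}{\min(r,b)}\,\cE_B(\varphi)^{1/2}.
\end{equation*}
Summing over $r$, we see that $\varphi(x)$ differs from the average over $B$ by at most $C(1+\sqrt a/b)\cE_B(\varphi)^{1/2}$. The same holds for $\varphi(y)$. Hence $|\varphi(x)-\varphi(y)|^2\lesssim(1+a/b^2)\cE_B(\varphi)$, and we sum over $x$.
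\end{proof}

\section{A family of finite groups}\label{sec3}

In this section, all constants are absolute.

\begin{definition}
Let $n,D\ge2$. Consider the unital $\IF_5$-algebra with generators $e_i$, $i\in\IZ/2n$, and the following relations: $e_ie_j=0$ unless $j=i+1$, and every product of $D$ generators vanishes. A basis is formed by $1$ and the \emph{paths} $e_ie_{i+1}\cdots e_{i+\ell-1}$ with $1\le\ell<D$. We denote by $L(n,D)$ the finite group generated by the elements $u_i:=1+e_i$.
\end{definition}

Each $u_i$ has order $5$, and $u_i$ commutes with $u_j$ unless $j=i\pm1$. The group $\langle u_i,u_{i+1}\rangle$ is a quotient of the Heisenberg group over $\IF_5$. The group $\IZ/n$ acts on $L(n,D)$, with $x$ sending $u_i$ to $u_{i+2x}$.

\begin{lemma}\label{lm:size}
The following hold.
\begin{itemize}
\item[(a)] $|L(n,2)|=5^{2n}$, $|L(n,D+1)|\le5^{2n}|L(n,D)|$, and $|L(n,D)|\to\infty$ as $D\to\infty$.
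\item[(b)] Any proper subfamily of the $u_i$ generates a group of order at most $5^{4n^2}$.
\end{itemize}
\end{lemma}

\begin{proof}
There are $2n$ paths of each length. This gives the first two claims of (a), since the kernel of $L(n,D+1)\to L(n,D)$ lies in $1+\operatorname{span}\{\text{paths of length }D\}$. Write $u_0u_1\cdots u_{2n-1}=1+N$. Then $(1+N)^{5^r}=1+N^{5^r}$, and the term of lowest degree in $N^{5^r}$ is the sum of all paths of length $5^r$. So this element has order greater than $5^r$ when $D>5^r$.

For (b), note that at most $(2n)^2$ paths avoid a given $e_i$.
\end{proof}

Let $L=L(n,D)$ act on functions on $L$ by right translation. Let $P_i$ be the average over $\langle u_i\rangle$, let $Q_i=1-P_i$, and let $P_L$ be the average over $L$. Put
\begin{equation*}
P_\ev:=\prod_{x\in\IZ/n}P_{2x},\qquad P_\od:=\prod_{x\in\IZ/n}P_{2x+1}.
\end{equation*}
The factors in each product commute. All the operators $P_i,P_L,P_\ev,P_\od$ are orthogonal projections on $\ell^2(L)$ and contractions on $\ell^1(L)$.

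\begin{lemma}\label{lm:gap}
If $\psi\in\ell^2(L)$ and $|\supp\psi|\le|L|/2$, then
\begin{equation*}
\|\psi\|_2^2\lesssim\|(1-P_\ev)\psi\|_2^2+\|(1-P_\od)\psi\|_2^2.
\end{equation*}
\end{lemma}

\begin{proof}
We first consider $T=\sum_iQ_i$. An irreducible representation of the Heisenberg group over $\IF_5$ has dimension $1$ or $5$. In the second case, the two generators act as a cyclic shift and a modulation, so their fixed lines make an angle with cosine $5^{-1/2}$. Hence the nonzero eigenvalues of $Q_i+Q_{i+1}$ are at least $1-5^{-1/2}$. Equivalently,
\begin{equation*}
Q_iQ_{i+1}+Q_{i+1}Q_i\ge-5^{-1/2}(Q_i+Q_{i+1}).
\end{equation*}
For nonadjacent indices we have $Q_iQ_j\ge0$. Expanding $T^2$, we get $T^2\ge\gamma T$ with $\gamma=1-2/\sqrt5>0$. The kernel of $T$ consists of the constants. So $T\ge\gamma$ on their orthogonal complement $\mathcal H_0$, which is invariant under all the projections.

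Next, let $\zeta_0\in\mathcal H_0$ lie in the range of $P_\od$. For $0\le x<n$, put
\begin{equation*}
\zeta_{x+1}:=P_{2x}\zeta_x,\qquad\delta_x:=\|\zeta_x-\zeta_{x+1}\|_2.
\end{equation*}
Then $\zeta_n=P_\ev\zeta_0$ and $\sum_x\delta_x^2=\|\zeta_0\|_2^2-\|\zeta_n\|_2^2$. Let $i$ be odd, so that $Q_i\zeta_0=0$. If $2x\ne i\pm1$, then $\|Q_i\zeta_{x+1}\|_2\le\|Q_i\zeta_x\|_2$, because $P_{2x}$ commutes with $Q_i$. At each of the two other steps, this norm increases by at most $\delta_x$. Therefore
\begin{equation*}
\gamma\|\zeta_n\|_2^2\le\langle T\zeta_n,\zeta_n\rangle=\sum_{i\text{ odd}}\|Q_i\zeta_n\|_2^2\le4\big(\|\zeta_0\|_2^2-\|\zeta_n\|_2^2\big).
\end{equation*}
Thus $P_\ev P_\od$ has norm at most $\rho:=2/\sqrt{4+\gamma}<1$ on $\mathcal H_0$. It follows that
\begin{equation*}
(1-\rho)\|\psi-P_L\psi\|_2\le\|\psi-P_\ev P_\od\psi\|_2\le\|(1-P_\ev)\psi\|_2+\|(1-P_\od)\psi\|_2.
\end{equation*}
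Finally, $\|P_L\psi\|_2^2\le\frac12\|\psi\|_2^2$ by the Cauchy--Schwarz inequality.
\end{proof}

\begin{proposition}\label{prop:lower}
Let $a\ge2$ and $b$ be powers of $2$ with $b^2\le a$, and let $n=ab^2$. Equip $G=L(n,D)\rtimes\IZ/n$ with the generators $u_0^{\pm1},u_1^{\pm1}\in L$ and $\pm1,\pm a,\pm ab\in\IZ/n$. Then
\begin{equation*}
\Phi_1^G(|L|/2)\gtrsim\frac1n,\qquad\Phi_2^G(|L|/2)\gtrsim\frac1{a^2}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $|\supp f|\le|L|/2$, and write $f_x(l)=f(l,x)$. Right multiplication by $u_0$ or $u_1$ sends $(l,x)$ to $(lu_{2x},x)$ or $(lu_{2x+1},x)$, respectively. So, for $p=1,2$,
\begin{equation}\label{eq:energy}
\sum_{x\in\IZ/n}\bigg(\|Q_{2x}f_x\|_p^p+\|Q_{2x+1}f_x\|_p^p+\sum_{s\in\{1,a,ab\}}\|f_{x+s}-f_x\|_p^p\bigg)\lesssim\cE_p(f).
\end{equation}

Let $p=2$. The map $y\mapsto y_1+ay_2+aby_3$ identifies the box of Lemma~\ref{lm:hardy} with $\IZ/n$, and sends its edges to steps of size $1$, $a$ or $ab$. Choose an orthonormal basis of the range of $1-P_\ev$ consisting of joint eigenvectors of the $P_{2x}$. For each basis vector $\zeta$, there is $y$ with $Q_{2y}\zeta=\zeta$. Apply Lemma~\ref{lm:hardy} to $x\mapsto\langle f_x,\zeta\rangle$ at this point $y$, and sum over $\zeta$. Since $n\le a^2$, \eqref{eq:energy} gives
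\begin{equation*}
\sum_x\|(1-P_\ev)f_x\|_2^2\lesssim a^2\cE_2(f).
\end{equation*}
The same holds for $P_\od$. Applying Lemma~\ref{lm:gap} to each $f_x$, we obtain $\|f\|_2^2\lesssim a^2\cE_2(f)$.

Let $p=1$. We may assume that $f$ is an indicator function. For $0\le x<n$, put $d_x:=\|P_{2x}\cdots P_2P_0f_0-f_x\|_1$. Then $d_0=\|Q_0f_0\|_1$, and
\begin{equation*}
d_x\le d_{x-1}+\|f_{x-1}-f_x\|_1+\|Q_{2x}f_x\|_1.
\end{equation*}
By \eqref{eq:energy}, $d_{n-1}\lesssim\cE_1(f)$ and $\|f_x-f_0\|_1\lesssim\cE_1(f)$ for all $x$. Hence $\|(1-P_\ev)f_0\|_1\lesssim\cE_1(f)$, and likewise for $P_\od$. The functions $(1-P_\ev)f_0$ and $(1-P_\od)f_0$ take values in $[-1,1]$, so their squared $\ell^2$ norms are at most their $\ell^1$ norms. Lemma~\ref{lm:gap} now gives $\|f_0\|_1=\|f_0\|_2^2\lesssim\cE_1(f)$. Consequently $\|f_x\|_1\lesssim\cE_1(f)$ for all $x$, and $\|f\|_1\lesssim n\,\cE_1(f)$.
\end{proof}

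\section{Profiles of diagonal products}\label{sec4}

\subsection{Test functions}
Let $L_1,L_2,\dots$ be finite groups on which $\IZ^3$ acts by automorphisms, and let $\alpha,\beta\in\prod_kL_k$. We consider the group
\begin{equation}\label{eq:Gamma}
\Gamma\subset\Big(\prod_kL_k\Big)\rtimes\IZ^3
\end{equation}
generated by $\alpha^{\pm1}$, $\beta^{\pm1}$ and the six unit vectors of $\IZ^3$. Let $\alpha_y,\beta_y$ be the images of $\alpha,\beta$ under $y\in\IZ^3$. For $Y\subset\IZ^3$, put
\begin{equation*}
K_Y:=\langle\alpha_y,\beta_y:\ y\in Y\rangle.
\end{equation*}
Then $\Gamma=K_{\IZ^3}\rtimes\IZ^3$. Suppose that $Y$ and $K_Y$ are finite, and that $\varphi\ne0$ is supported in $Y$. The function $f(l,y)=1_{K_Y}(l)\varphi(y)$ is invariant under right multiplication by $\alpha$ and $\beta$. Hence
\begin{equation}\label{eq:test}
\Phi_p^\Gamma\big(|K_Y||Y|\big)\le\frac{\cE_p(\varphi)}{\|\varphi\|_p^p},
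\end{equation}
where the right side is computed in $\IZ^3$.

\subsection{Prescribed profiles}
Fix $\theta$ and $\omega$ as in Theorem~\ref{thm:main}. The assumptions imply that $\omega$ is continuous and that $\omega(2x)\le2\omega(x)$. Put $x_k:=\min\{x:\omega(x)=2^k\}$. Then
\begin{equation}\label{eq:xk}
x_{k+1}\ge32x_k,\qquad x_k\ge2^{5k}.
\end{equation}
For $k\ge1$, define
\begin{equation*}
a_k:=2^{\lceil\theta k/2\rceil},\qquad b_k:=2^{\lfloor(2-\theta)k/4\rfloor},\qquad n_k:=a_kb_k^2.
\end{equation*}
These numbers satisfy
\begin{equation*}
b_k^2\le a_k,\qquad 2^{k/2}\le a_k\le2^k,\qquad a_k^2\asymp2^{\theta k},\qquad2^{k-2}\le n_k\le2^{k+1}.
\end{equation*}
Let $L_k:=L(n_k,D_k)$, where $D_k\ge2$ is the least integer for which $|L_k|\ge2e^{x_k}$. By Lemma~\ref{lm:size}(a) and \eqref{eq:xk},
\begin{equation}\label{eq:Lk}
\log|L_k|\lesssim x_k.
\end{equation}
Let $\IZ^3$ act on $L_k$ through the homomorphism
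\begin{equation*}
\pi_k:\IZ^3\to\IZ/n_k,\qquad\pi_k(y)=y_1+a_ky_2+a_kb_ky_3.
\end{equation*}
Let $\alpha$ have all its coordinates equal to $u_0$, and let $\beta$ have all its coordinates equal to $u_1$. This defines a group $\Gamma=\Gamma(\theta,\omega)$ as in \eqref{eq:Gamma}. The $k$-th coordinates of $\alpha_y$ and $\beta_y$ are $u_{2\pi_k(y)}$ and $u_{2\pi_k(y)+1}$.

\begin{lemma}\label{lm:count}
Let $R\ge2$ be an integer and $Y\subset[0,R)^3$. Suppose that $\pi_j(Y)\ne\IZ/n_j$ for every $j\ge k$ with $a_j\le R$. Then
\begin{equation*}
|K_Y|\le e^{CR^5}\prod_{j<k}|L_j|.
\end{equation*}
\end{lemma}

\begin{proof}
It suffices to bound the images of $K_Y$ in two partial products.

First consider the indices $j\ge k$ with $a_j\le R$. There are at most $2\log_2R$ of them, and $n_j\le R^2$ for each. By Lemma~\ref{lm:size}(b), the image of $K_Y$ in each $L_j$ has order at most $5^{4R^4}$.

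Now consider the indices $j\ge k$ with $a_j>R$. For $y\in[0,R)^3$, we have
\begin{equation*}
2\pi_j(y)=2a_jr_j(y)+2y_1,\qquad\text{where }r_j(y):=y_2+b_jy_3\bmod b_j^2.
\end{equation*}
So the generators $u_i$ that occur have their indices in the segments $2a_jr+[0,2R)$, one for each value $r$ of $r_j$. Since $a_j>R$, consecutive segments are separated by gaps. The generators in one segment generate a quotient of the group of upper unitriangular matrices of size $2R+1$ over $\IF_5$, and different segments commute.

Let $U_j$ be the product of copies of this matrix group, indexed by the level sets of $r_j$ in $[0,R)^2$. It has order at most $5^{3R^4}$. Mark in $U_j$ the elementary matrices corresponding to the $\alpha_y$ and $\beta_y$. Then there is a homomorphism $U_j\to L_j$ sending the marked elements to the $j$-th coordinates of the $\alpha_y$ and $\beta_y$.

The marked group $U_j$ depends only on the partition of $[0,R)^2$ into level sets of $r_j$. This partition depends only on $b_j$, and consists of points when $b_j\ge R$. As $b_j$ is a power of $2$, at most $2+\log_2R$ marked groups occur. The image of $K_Y$ in the product of all these $L_j$ is a quotient of a subgroup of the product of those few marked groups. So its order is at most $e^{CR^4\log R}$.
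\end{proof}

\begin{theorem}\label{thm:profile}
The group $\Gamma=\Gamma(\theta,\omega)$ is an extension of $\IZ^3$ by a locally finite normal subgroup. For $v\ge e$,
\begin{equation*}
\Phi_1^\Gamma(v)\asymp\omega(\log v)^{-1},\qquad\Phi_2^\Gamma(v)\asymp\omega(\log v)^{-\theta}.
\end{equation*}
\end{theorem}

\begin{proof}
Given $R$, apply Lemma~\ref{lm:count} with $k$ so large that $a_k>R$. It shows that $K_Y$ is finite for $Y=[0,R)^3$, and hence for every finite $Y$. This proves the first claim.

The group $L_k\rtimes\IZ/n_k$, with the generators of Proposition~\ref{prop:lower}, is a quotient of $\Gamma$. Since $|L_k|/2\ge e^{x_k}$, \eqref{eq:quot} gives
\begin{equation}\label{eq:low}
\Phi_1^\Gamma(e^{x_k})\gtrsim2^{-k},\qquad\Phi_2^\Gamma(e^{x_k})\gtrsim2^{-\theta k}.
\end{equation}

We turn to the upper bounds, for $k\ge4$. For $p=1$, take $R=2^k$. For each $j\ge k$, choose a fiber of $\pi_j$ that contains at most $R^3/n_j$ points of $[0,R)^3$. Remove all these fibers from $[0,R)^3$, and call the remaining set $Y$. The number of removed points is at most
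\begin{equation*}
R^3\sum_{j\ge k}\frac1{n_j}\le8\cdot2^{-k}R^3.
\end{equation*}
So $|Y|\ge R^3/2$, and $\cE_1(1_Y)\lesssim R^2+2^{-k}R^3\lesssim2^{-k}|Y|$.

For $p=2$, take $R=a_k-1$ and $Y=[0,R)^3$. Then $a_j>R$ for all $j\ge k$. The first Dirichlet eigenfunction $\varphi$ of $Y$ satisfies $\cE_2(\varphi)\lesssim a_k^{-2}\|\varphi\|_2^2$.

In both cases Lemma~\ref{lm:count} applies, with $R\le2^k$. By \eqref{eq:xk} and \eqref{eq:Lk},
\begin{equation*}
\log\big(|K_Y||Y|\big)\lesssim2^{5k}+\sum_{j<k}x_j\lesssim x_k.
\end{equation*}
So the left side is at most $x_{k+m}$, for a fixed integer $m$. Now \eqref{eq:test} yields
\begin{equation}\label{eq:up}
\Phi_1^\Gamma(e^{x_{k+m}})\lesssim2^{-k},\qquad\Phi_2^\Gamma(e^{x_{k+m}})\lesssim2^{-\theta k}.
\end{equation}
The profiles are nonincreasing, and $\omega(x_k)=2^k$. The theorem therefore follows from \eqref{eq:low} and \eqref{eq:up}.
\end{proof}

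\subsection{A solvable example}
In the next construction, forbidding a few sites saves only a constant factor in the logarithm of the volume. This is enough to disprove \eqref{eq:question}.

\begin{proof}[Proof of Theorem~\ref{thm:solv}]
Let $m$ be a large power of $2$. Put $X=(\IZ/m)^3$, $n=m^3$ and $A=\IF_2^X$. For $x\in X$, let $X(x)$ be the set of points whose $\ell^\infty$ distance from $x$ is greater than $m/8$. Define
\begin{equation*}
I:=\{(x,\eta):\ x\in X,\ \eta\in\IF_2^{X(x)}\},\qquad N:=|I|\ge2^{n/2}.
\end{equation*}
An element $\zeta\in A$ acts on $I$ by $(x,\eta)\mapsto(x,\eta+\zeta|_{X(x)})$. Put $L=\IF_2^I\rtimes A$. This group is metabelian, and $X$ acts on it by translations. We equip $G=L\rtimes X$ with the unit translations and the generators $\delta_0\in A$ and $\delta_{(0,0)}\in\IF_2^I$. At the point $(\tau,\zeta,x)\in G$, the first of these two generators flips $\zeta(x)$, and the second flips $\tau(x,\zeta|_{X(x)})$.

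We claim that
\begin{equation}\label{eq:solvlow}
\Phi_2^G(2^{N/10})\gtrsim\frac1n.
\end{equation}
First, every function $\varphi$ on $A\rtimes X$, with mean $\bar\varphi$, satisfies $\|\varphi-\bar\varphi\|_2^2\lesssim n\,\cE_2(\varphi)$. To see this, take the Fourier transform in $\zeta$. For a nontrivial character, apply Lemma~\ref{lm:hardy} at a site $y$ where the character is nontrivial. For the trivial character, apply it after subtracting a constant. Consequently, if $Z\subset A\rtimes X$ has density at least $1/4$, then
\begin{equation}\label{eq:dense}
\|\varphi\|_2^2\lesssim n\,\cE_2(\varphi)+\sum_Z|\varphi|^2.
\end{equation}
Now let $f$ be a function on $G$ with $|\supp f|\le2^{N/10}$. Let $f_\xi$, for $\xi\in\IF_2^I$, be its unitary Fourier transform in $\tau$. Then
\begin{equation*}
\cE_2(f)\asymp\sum_\xi\bigg(\cE_2(f_\xi)+\sum_{Z_\xi}|f_\xi|^2\bigg),\qquad Z_\xi:=\{(\zeta,x):\ \xi(x,\zeta|_{X(x)})=1\}.
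\end{equation*}
The density of $Z_\xi$ is the proportion of nonzero coordinates of $\xi$. By Hoeffding's inequality, it is less than $1/4$ for at most $e^{-N/8}2^N$ vectors $\xi$. By the Cauchy--Schwarz inequality, $\|f_\xi\|_2^2\le2^{N/10}2^{-N}\|f\|_2^2$ for every $\xi$. So these exceptional vectors carry at most half of $\|f\|_2^2$. Applying \eqref{eq:dense} to the others proves \eqref{eq:solvlow}.

Choose $m_1<m_2<\cdots$, and denote the corresponding objects by $n_k,N_k,L_k$. We require that $m_1$ is large, that $m_{k+1}>8n_k$, and that $2^{m_{k+1}}\ge\prod_{j\le k}|L_j|$. Define $\Gamma$ by \eqref{eq:Gamma}, where the coordinates of $\alpha$ are $\delta_0$ and those of $\beta$ are $\delta_{(0,0)}$. Then $\Gamma$ has derived length at most three.

Fix $k$. Let $Y$ be the cube $[0,n_k)^3$ with all points of $(\frac{m_k}2\IZ)^3$ removed. Then $\cE_1(1_Y)\lesssim|Y|/n_k$. The image of $Y$ in $X$ misses the set $\Sigma=\{0,m_k/2\}^3$, and each $X(x)$ contains at least seven points of $\Sigma$.

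Let $(\tau,\zeta)$ be in the image of $K_Y$ in $L_k$. Then $\zeta$ vanishes on $\Sigma$, and $\tau$ is supported on the pairs $(x,\eta)$ for which $\eta$ vanishes on $\Sigma\cap X(x)$. So this image has order at most $2^{n_k+N_k/128}$. In the factors $L_j$ with $j>k$, the involutions $\alpha_y,\beta_y$, $y\in Y$, all commute, because $Y$ has diameter less than $m_j/8$. So the image of $K_Y$ in $\prod_{j>k}L_j$ has order at most $2^{2n_k^3}$. Altogether,
\begin{equation*}
\log_2\big(|K_Y||Y|\big)\le m_k+n_k+\frac{N_k}{128}+2n_k^3+3\log_2n_k\le\frac{N_k}{100}.
\end{equation*}
Put $v_k=2^{N_k/100}$. By \eqref{eq:test}, $\Phi_1^\Gamma(v_k)\lesssim1/n_k$. By \eqref{eq:quot} and \eqref{eq:solvlow}, $\Phi_2^\Gamma(v_k^{10})\gtrsim1/n_k$.
\end{proof}

\section{Unboundedness of the Riesz transform}\label{sec5}

The obstruction to boundedness is a function whose jumps have density $\varepsilon$, but which is smoothed out in time $1/\varepsilon$ instead of $1/\varepsilon^2$.

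\begin{definition}\label{def:B}
A finitely generated group $\Gamma$ has \emph{bottlenecks} if there is $C$ with the following property. For every sufficiently small $\varepsilon>0$, there is a nonzero finitely supported $f:\Gamma\to\{0,\pm1\}$ such that
\begin{align}
\cE_2(f)&\le C\varepsilon\|f\|_2^2,\label{eq:B1}\\
|\langle u,f\rangle|&\le C\big(\varepsilon^{-1/2}\cE_2(u)^{1/2}+\varepsilon^{1/2}\|u\|_2\big)\|f\|_2\qquad\text{for all }u\in\ell^2(\Gamma).\label{eq:B2}
\end{align}
\end{definition}

\begin{proposition}\label{prop:riesz}
If $\Gamma$ has bottlenecks, then the conclusions of Theorem~\ref{thm:main}(ii) hold on every $\Gamma$-cover.
\end{proposition}

\begin{proof}
The upper bounds are contained in Lemma~\ref{lm:upper}. Let $2<p<\infty$ and $\frac1p+\frac1q=1$. Take $f$ as in Definition~\ref{def:B}, and put $\varphi=\sE f$ and $N=\|f\|_2^2$. Since $f$ takes values in $\{0,\pm1\}$, we have $\cE_q(f)\le\cE_2(f)$. So \eqref{eq:ext} and \eqref{eq:B1} give, for small $\varepsilon$,
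\begin{equation*}
\|\varphi\|_2^2\asymp N,\qquad\|\varphi\|_p\lesssim N^{1/p},\qquad\|\nabla\varphi\|_q\lesssim(\varepsilon N)^{1/q}.
\end{equation*}
Apply \eqref{eq:B2} to $u=\sR e^{-t\Delta}\varphi$. Using \eqref{eq:res} and $\bG_2(t)\le t^{-1/2}$, we obtain
\begin{equation*}
\langle e^{-t\Delta}\varphi,\varphi\rangle\lesssim\big((\varepsilon t)^{-1/2}+\varepsilon^{1/2}\big)N.
\end{equation*}
Choose $t=C_1/\varepsilon$, where $C_1$ is a large constant. For small $\varepsilon$, the left side is then at most $\frac12\|\varphi\|_2^2$. Hence
\begin{equation*}
N\lesssim\langle\varphi-e^{-t\Delta}\varphi,\varphi\rangle=\int_0^t\langle\nabla e^{-s\Delta}\varphi,\nabla\varphi\rangle\,ds\lesssim\varepsilon^{1/q}N\int_0^t\bG_p(s)\,ds.
\end{equation*}
Thus $\int_0^t\bG_p\ge ct^{1/q}$ for all large $t$. On the other hand, $\int_0^t\bG_p\le Ct^{1/q}$ for $t\ge1$, by Lemma~\ref{lm:upper}. Since $\bG_p$ is nonincreasing, for $\lambda>1$ and large $t$ we get
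\begin{equation*}
\lambda t\,\bG_p(t)\ge\int_t^{\lambda t}\bG_p(s)\,ds\ge(c\lambda^{1/q}-C)\,t^{1/q}.
\end{equation*}
Fixing a large $\lambda$, we conclude that $\bG_p(t)\gtrsim t^{-1/p}$ for large $t$. By monotonicity, this holds for all $t\ge1$.

The heat semigroup is bounded and analytic on $L^p$ \cite{Ste70}. So $\|(\Delta+\kappa)^{1/2}e^{-t\Delta}\|_{p,p}\lesssim t^{-1/2}$ whenever $0\le\kappa\le1/t$. For such $\kappa$ and for $t\ge1$,
\begin{equation*}
t^{-1/p}\lesssim\bG_p(t)\lesssim t^{-1/2}\|\nabla(\Delta+\kappa)^{-1/2}\|_{p,p}.
\end{equation*}
Taking $t=1/\kappa$ gives the remaining bound in \eqref{eq:rates}. Taking $\kappa=0$ and letting $t\to\infty$ shows that $\nabla\Delta^{-1/2}$ is unbounded.
\end{proof}

The groups of Section~\ref{sec4} are not given by finite presentations. For Theorem~\ref{thm:univ} we use a second source of bottlenecks.

\begin{proposition}\label{prop:wreath}
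Let a finitely generated amenable group $G$ act transitively on a set $X$, with transient Schreier graph. Then $\Gamma=\big(\bigoplus_X\IF_2\big)\rtimes G$ has bottlenecks.
\end{proposition}

\begin{proof}
Fix $o\in X$ and a finite symmetric generating set $S_0$ of $G$. We generate $\Gamma$ by $S_0$ and the involution $\tau=\delta_o$. For $g=(l,h)$ and $s\in S_0$, we have $gs=(l,hs)$ and $g\tau=(l+\delta_{ho},h)$.

Let $P$ be the transition operator of the simple random walk on the Schreier graph. Put
\begin{equation*}
w:=\sum_{k<m}P^k\delta_o,\qquad\nu:=P^m\delta_o,\qquad\text{so that}\quad(1-P)w=\delta_o-\nu.
\end{equation*}
By transience, $\langle(1-P)w,w\rangle\le w(o)\le C$ uniformly in $m$, and we can choose $m$ with $\|\nu\|_2\le\varepsilon$. The group $\Gamma$ is amenable. So there is a finite set $F=F\tau\subset\Gamma$ with at most $\varepsilon^2|F|$ boundary edges.

Let $\xi_x\in\{0,1\}$, $x\in X$, be independent random variables of mean $\varepsilon$. For $g=(l,h)$, define
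\begin{align*}
\chi(g)&:=(-1)^{\sum_x\xi_xl(x)},&V(g)&:=\xi_{ho},\\
W(g)&:=\sum_x(\xi_x-\varepsilon)\,w(h^{-1}x),&Z(g)&:=\sum_x(\xi_x-\varepsilon)\,\nu(h^{-1}x).
\end{align*}
Then $\chi(gs)=\chi(g)$ for $s\in S_0$, and $\chi(g\tau)=(-1)^{V(g)}\chi(g)$. Let $Q$ be the average of the right translations by $S_0$. The equation for $w$ gives the pointwise identity
\begin{equation}\label{eq:identity}
\varepsilon=V-(1-Q)W-Z.
\end{equation}
For each $g$ and each $s\in S_0$, we have
\begin{equation*}
\mathbb E\,V(g)=\varepsilon,\qquad\mathbb E|W(gs)-W(g)|^2\lesssim\varepsilon,\qquad\mathbb E\,Z(g)^2\le\varepsilon^3.
\end{equation*}
Write $dW$ for the difference of $W$ along an $S_0$-edge. By Markov's inequality, we can fix $\xi$ so that
\begin{equation}\label{eq:choice}
\sum_FV+\sum_{\text{edges in }F}|dW|^2\lesssim\varepsilon|F|,\qquad
\sum_FZ^2+\sum_{\text{boundary edges}}|dW|^2\lesssim\varepsilon^3|F|.
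\end{equation}

Put $f=1_F\chi$. Apart from the boundary edges, $f$ jumps only along the $\tau$-edges on which $V=1$. This gives \eqref{eq:B1}. To prove \eqref{eq:B2}, multiply \eqref{eq:identity} by $uf$ and sum over $\Gamma$. We estimate the three terms by \eqref{eq:choice}. Pairing $g$ with $g\tau$, we get
\begin{equation*}
\bigg|\sum ufV\bigg|=\frac12\bigg|\sum_{g\in F}\big(u(g)-u(g\tau)\big)\chi(g)V(g)\bigg|\lesssim(\varepsilon|F|)^{1/2}\cE_2(u)^{1/2}.
\end{equation*}
Since $\chi$ is constant along $S_0$-edges, summation by parts gives
\begin{equation*}
\bigg|\sum uf\,(1-Q)W\bigg|\lesssim(\varepsilon|F|)^{1/2}\cE_2(u)^{1/2}+(\varepsilon^3|F|)^{1/2}\|u\|_2.
\end{equation*}
Finally, $|\sum ufZ|\lesssim(\varepsilon^3|F|)^{1/2}\|u\|_2$. Dividing by $\varepsilon$, we arrive at \eqref{eq:B2}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:univ}]
Let $T$ be the disjoint union of three copies of $\mathbb N$. Houghton's group $\mathsf H_3$ consists of the permutations of $T$ that are eventually translations on each copy. It contains the finitary symmetric group as a normal subgroup with quotient $\IZ^2$. Hence it is amenable and acts $2$-transitively on $T$. It is finitely presented \cite{Bro87}, and its point stabilizers are isomorphic to $\mathsf H_3$.

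Let $G=\mathsf H_3\times\mathsf H_3\times\mathsf H_3$ act on $X=T^3$. Among the generators of each factor, we include an element that shifts the union of two copies of $\mathbb N$ like a line. Then the Schreier graph contains $\IZ^3$ as a subgraph, so it is transient. By Proposition~\ref{prop:wreath}, $\Gamma=(\bigoplus_X\IF_2)\rtimes G$ has bottlenecks.

By Cornulier's theorem \cite[Theorem 1.1]{Cor06}, a group of this form is finitely presented if $G$ is finitely presented, the point stabilizers are finitely generated, and $G$ has finitely many orbits on $X\times X$. All three conditions hold here. So $\Gamma$ is the fundamental group of a closed $n$-manifold for every $n\ge4$, and Proposition~\ref{prop:riesz} applies to its universal cover.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma=\Gamma(\theta,\omega)$ be the group of Section~\ref{sec4}, and let $M$ be a $\Gamma$-cover.

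\textbf{Step 1: the profiles.}
By Theorem~\ref{thm:profile}, $\Gamma$ is elementary amenable and has the stated profiles. Since $\omega(2x)\le2\omega(x)$, multiplying $v$ by a constant changes $\omega(\log v)$ by a bounded factor. So Lemma~\ref{lm:disc} gives the same estimates on $M$ for large $v$. They extend to all $v\ge e$ by monotonicity. This proves (i).

\textbf{Step 2: bottlenecks for $\theta=1$.}
Given a small $\varepsilon$, choose $v$ with $\omega(\log v)=1/\varepsilon$. Then $v\ge1/\varepsilon$. By Step 1, there is a set $F$ with $|F|\le v$ such that $f=1_F$ satisfies
\begin{equation*}
\cE_2(f)=\cE_1(f)\lesssim\varepsilon|F|.
\end{equation*}
Moreover, $\Phi_2^\Gamma(v^2)\gtrsim\varepsilon$. Let $0\ne u\in\ell^2(\Gamma)$, and put $u'=(|u|-\|u\|_2/v)_+$. Then $|\supp u'|\le v^2$ and $\cE_2(u')\le\cE_2(u)$. Hence
\begin{equation*}
|\langle u,f\rangle|\le\|u'\|_2\|f\|_2+\frac{|F|}v\|u\|_2\lesssim\big(\varepsilon^{-1/2}\cE_2(u)^{1/2}+\varepsilon^{1/2}\|u\|_2\big)\|f\|_2.
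\end{equation*}
So $\Gamma$ has bottlenecks.

\textbf{Step 3: the Riesz transform.}
Part (ii) now follows from Proposition~\ref{prop:riesz}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:heat}]
Apply Theorem~\ref{thm:main} with $\omega(x)=x^\sigma$, and put $\gamma=\sigma\theta$. We use the standard passage from the spectral profile to the heat kernel \cite{Gri94}.

Let $u=H(x,\cdot,t)$ and $J(t)=\|u\|_2^2=H(x,x,2t)$. Since $\|u\|_1\le1$, the function $(u-J/4)_+$ is supported in a set of volume at most $4/J$, and its squared $L^2$ norm is at least $J/2$. Therefore
\begin{equation*}
J'=-2\|\nabla u\|_2^2\le-\Phi_2^M(4/J)\,J.
\end{equation*}
For $t\ge1$, $J(t)$ is bounded uniformly in $x$. So $y=\log(e+4/J)$ satisfies $y'\gtrsim y^{-\gamma}$. This gives $-\log H(x,x,2t)\gtrsim t^{1/(1+\gamma)}$ for large $t$.

Conversely, for large $v$ there is a bounded open set $\Omega$ with $\mu(\Omega)\le v$ whose first Dirichlet eigenvalue $\lambda(\Omega)$ is at most $C(\log v)^{-\gamma}$. Comparing with the trace of the Dirichlet heat semigroup, we get
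\begin{equation*}
v\sup_xH(x,x,t)\ge\int_\Omega H(x,x,t)\,d\mu(x)\ge e^{-t\lambda(\Omega)}.
\end{equation*}
The choice $\log v=t^{1/(1+\gamma)}$ gives the reverse estimate.
\end{proof}

\begin{remark}
We do not know whether \eqref{eq:question} can fail for a finitely presented group, or for a metabelian group.
\end{remark}

\end{document}
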